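# On three-dimensional faces of five-dimensional convex polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every convex polytope of dimension at least 5 has a 3-dimensional face with at most 41 facets. In dimension 4 no such bound exists. Thus 5 is the least dimension which forces a 3-dimensional face from a finite list. This improves the dimension 9 of Meisinger, Kleinschmidt and Kalai.

More exactly, the average number of facets of the 3-dimensional faces of any 5-dimensional polytope is less than 42. The proof uses Hodge–Riemann relations for weights on polygons and an inequality for planar graphs. It requires no computer calculations.

## 0. Introduction

We consider arbitrary convex polytopes $P$, not necessarily simple, simplicial or rational. We denote by $f_i=f_i(P)$ the number of $i$-dimensional faces (*$i$-faces*) of $P$. For $i<j$, we denote by $f_{ij}$ the number of pairs formed by an $i$-face and a $j$-face containing it. The 2-faces are called *polygons*. The ratio $f_{23}/f_3$ is the average number of facets of a 3-face of $P$.

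By Euler's formula, a polytope of dimension at least 3 has a polygon with at most five sides. We study the corresponding problem for 3-faces:

*What is the least $d$ such that every $d$-dimensional polytope has a 3-face belonging to a fixed finite list of combinatorial types?*

This is one of the problems about unavoidable faces which go back to Perles and Shephard [PS] and Kalai [Kal]. Products of two polygons show that $d\ge5$. For simple 5-polytopes, Nikulin [N] proved that $f_{23}<12f_3$, and Khovanskii [Kh] extended his estimates to polytopes which are simple at the edges.

For general polytopes, the earlier results use linear programming on flag numbers. Meisinger, Kleinschmidt and Kalai [MKK] proved that a rational polytope of dimension at least 9 has a 3-face with fewer than 78 vertices or fewer than 78 facets. The rationality assumption can be dropped by Karu's theorem [Kar]. In dimension 5 they obtained a finite list only for quotients (intervals of the face lattice) instead of faces. Recently De Loera, Fang, Guo, Lu and Zheng [DFGLZ] found a 3-face with at most 13 facets in every polytope of dimension at least 15. These results leave open the dimensions 5, 6, 7 and 8.

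We show that the answer is $d=5$.

**Theorem 0.1.** *Every 5-dimensional convex polytope satisfies*
$$
f_{23}<42f_3. \tag{0.1}
$$

**Theorem 0.2.** *Every convex polytope of dimension at least 5 has a 3-face with at most 41 facets, and hence with at most 78 vertices. For every $M$ there is a 4-dimensional polytope all of whose 3-faces have more than $M$ facets.*

In Sect. 1 we prove that $f_2\le4f_3$ for any 5-polytope. For this we use McMullen's algebra of weights [M1], [M2] and the signature of the Hessian of the volume [I]. In Sect. 2 we prove a self-dual linear inequality for flag numbers of 5-polytopes. It replaces the fact, true for simple polytopes, that each polygon lies in exactly three 3-faces. In Sect. 3 we combine the two inequalities to prove Theorems 0.1 and 0.2, and give two corollaries.

The dimension 5 is optimal. We do not determine the best constant in (0.1); it lies between 12 and 42.

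## 1. Weights on polygons. The number of polygons of a 5-dimensional polytope

### 1.1. Known results about weights and volumes

Let $P$ be a polytope in a Euclidean space. We regard $P$ as a face of itself. For a face $G$ of $P$ and a facet $T$ of $G$, let $u(T,G)$ be the unit outer normal to $T$ which is parallel to $G$. We put
$$
h(T,G)=\langle u(T,G),x\rangle,\qquad x\in T .
$$
A real function $\omega$ on the set of $k$-faces of $P$ is called a *$k$-weight* if
$$
\sum_{T\subset G}\omega(T)\,u(T,G)=0 \tag{1.1.1}
$$
for every $(k+1)$-face $G$, where $T$ runs through the facets of $G$. The $k$-weights form a vector space $\Omega^k(P)$, and we put $\Omega(P)=\bigoplus_k\Omega^k(P)$. The lengths of the edges give a 1-weight $\ell_P$.

The following theorem is due to McMullen [M1], [M2]. See also [FS] for the rational case.

**Theorem 1.1.1.** *The spaces $\Omega(P)$ are commutative associative graded $\mathbb R$-algebras with the following properties.*

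*(a) For any face $F$ of $P$, the restriction $\Omega(P)\to\Omega(F)$ is a homomorphism of algebras.*

*(b) For $\omega\in\Omega^k(P)$ and a $(k+1)$-face $G$,*
$$
(\ell_P\,\omega)(G)=\sum_{T\subset G}\omega(T)\,h(T,G). \tag{1.1.2}
$$

*(c) Let $P$ and $Q$ be $d$-polytopes in $\mathbb R^d$ such that the normal fan of $Q$ refines that of $P$. For a $k$-face $T'$ of $Q$, let $T$ be the face of $P$ whose normal cone is the smallest one containing the normal cone of $T'$. For $\omega\in\Omega^k(P)$, put $\omega'(T')=\omega(T)$ if $\dim T=k$, and $\omega'(T')=0$ otherwise. Then $\omega\mapsto\omega'$ is an injective homomorphism of algebras $\Omega(P)\to\Omega(Q)$. In degree $d$ one has $\omega'(Q)=\omega(P)$.*

Now let $u_1,\dots,u_n$ be the unit outer normals to the facets of a 4-polytope in $\mathbb R^4$. For $a\in\mathbb R^n$ we put
$$
Q(a)=\{x\in\mathbb R^4\mid \langle u_i,x\rangle\le a_i,\ \ 1\le i\le n\},
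\qquad V(a)=\operatorname{vol}Q(a).
$$
Suppose that $Q$ is a simple polytope with these facet normals. The vectors $a$ for which $Q(a)$ has the same normal fan as $Q$ form an open cone $K(Q)$. On this cone the edge lengths of $Q(a)$ are linear functions of $a$. Hence they define a linear map
$$
\lambda:\mathbb R^n\to\Omega^1(Q).
$$

We need the 4-dimensional case of McMullen's theorem on simple polytopes [M1], [M2]. See also [T].

**Theorem 1.1.2.** *Let $Q$ be a simple 4-polytope with $n$ facets. The map $\lambda$ is surjective, $\dim\Omega^1(Q)=n-4$, and*
$$
(\lambda(a)^4)(Q)=24\,V(a),\qquad a\in K(Q). \tag{1.1.3}
$$
*The symmetric bilinear form*
$$
(\alpha,\beta)=(\alpha\beta)(Q),\qquad \alpha,\beta\in\Omega^2(Q), \tag{1.1.4}
$$
*is non-degenerate and has exactly $n-5$ negative squares.*

The last statement follows from the Hodge–Riemann relations. The space $\Omega^2(Q)$ is the orthogonal sum of three subspaces coming from primitive weights of degrees 0, 1 and 2. The form is positive, negative and positive definite on them respectively. The second subspace has dimension $\dim\Omega^1(Q)-1=n-5$.

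The next theorem holds for non-simple polytopes too. Izmestiev [I, Appendix] derives it from the second Minkowski inequality and Bol's description of the case of equality.

**Theorem 1.1.3.** *Let $Q(a^0)$ be a 4-polytope whose facet normals are exactly $u_1,\dots,u_n$. Then $V$ is twice continuously differentiable near $a^0$. Its Hessian at $a^0$ has corank 4 and exactly one positive eigenvalue, counted with multiplicity.*

### 1.2. Primitive weights on 4-dimensional polytopes

For a polytope $P$ of any dimension, we call a 2-weight $\omega$ *primitive* if $\ell_P\,\omega=0$.

**Lemma 1.2.1.** *Let $F$ be any 4-polytope and $\omega$ a non-zero primitive 2-weight on $F$. Then $(\omega^2)(F)>0$.*

*Proof.* Write $F=Q(a^0)$, where $u_1,\dots,u_n$ are the facet normals of $F$. Take a generic vector $y\in\mathbb R^n$. For all sufficiently small $t>0$, the polytopes $Q(a^0+ty)$ are simple, have $n$ facets, and have one and the same normal fan. This fan refines the normal fan of $F$. Let $Q$ be one of these polytopes. Then $a^0$ belongs to the closure of $K(Q)$.

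By Theorem 1.1.1(c), we can regard $\Omega(F)$ as a subalgebra of $\Omega(Q)$. Passing to the limit $t\to0$ in the edge lengths, we see that the weight $\ell=\ell_F$ equals $\lambda(a^0)$.

We differentiate (1.1.3) twice on the open cone $K(Q)$ and let $a$ tend to $a^0$. Since $V$ is twice continuously differentiable near $a^0$, we obtain
$$
\bigl(\ell\lambda(x),\ \ell\lambda(z)\bigr)=2\,\partial_x\partial_zV(a^0),
\qquad x,z\in\mathbb R^n. \tag{1.2.1}
$$
By Theorem 1.1.3, the form on the right has rank $n-4$ and has $n-5$ negative squares. The subspace
$$
U=\ell\cdot\Omega^1(Q)\subset\Omega^2(Q)
$$
has dimension at most $n-4$. Therefore $\dim U=n-4$, and the restriction of the form (1.1.4) to $U$ is non-degenerate with $n-5$ negative squares. By Theorem 1.1.2, the form on the whole of $\Omega^2(Q)$ is non-degenerate with the same number of negative squares. Hence it is positive definite on $U^\perp$.

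Since $\ell\omega=0$, for every $\xi\in\Omega^1(Q)$ we have
$$
(\omega,\ell\xi)=(\xi\,\ell\omega)(Q)=0 .
$$
Thus $\omega$ is a non-zero element of $U^\perp$, and $(\omega^2)(F)=(\omega,\omega)>0$. ∎

### 1.3. Primitive weights on 5-dimensional polytopes

We now pass from positivity on the facets to injectivity on the polytope. This step is McMullen's [M1], and it also appears in [T] and [Kar]. Lemma 1.2.1 allows us to apply it directly to weights on a non-simple polytope.

**Proposition 1.3.1.** *A 5-polytope $P$ has no non-zero primitive 2-weight.*

*Proof.* Place the origin in the interior of $P$. Then $h(F,P)>0$ for every facet $F$. Let $\omega\in\Omega^2(P)$ and $\ell_P\,\omega=0$. By (1.1.2),
$$
0=(\ell_P\,\omega^2)(P)=\sum_F h(F,P)\,(\omega^2)(F). \tag{1.3.1}
$$
By Theorem 1.1.1(a), the restriction $\omega_F$ of $\omega$ to $F$ is primitive, and $(\omega^2)(F)=(\omega_F^2)(F)$. By Lemma 1.2.1, each term in (1.3.1) is non-negative, and it vanishes only if $\omega_F=0$. So $\omega_F=0$ for all facets $F$. Every polygon lies in a facet, hence $\omega=0$. ∎

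**Theorem 1.3.2 (about the number of polygons).** *Every 5-polytope satisfies*
$$
f_2\le4f_3. \tag{1.3.2}
$$

*Proof.* A function $\omega$ on the polygons is a primitive 2-weight if and only if, for every 3-face $G$,
$$
\sum_{T\subset G}\omega(T)\,u(T,G)=0,\qquad
\sum_{T\subset G}\omega(T)\,h(T,G)=0 .
$$
The vectors $u(T,G)$ lie in the 3-dimensional space parallel to $G$. So each $G$ gives four scalar equations. Altogether we have $4f_3$ homogeneous linear equations in $f_2$ unknowns. By Proposition 1.3.1, they have only the zero solution. This gives (1.3.2). ∎

## 2. Incidences between polygons and 3-dimensional faces

### 2.1. Two inequalities for planar graphs

Both inequalities below are standard consequences of Euler's formula. We write $t^+=\max(t,0)$.

**Lemma 2.1.1.** *Let a simple planar graph have $n\ge4$ vertices and $m$ edges. Then*
$$
m\le3n-6, \tag{2.1.1}
$$
$$
\sum_v(\deg v-6)^+\le2n-8. \tag{2.1.2}
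$$

*Proof.* The inequality (2.1.1) is classical. To prove (2.1.2), let $X$ be the set of vertices of degree at least 7. If $X$ is empty, then (2.1.2) follows from $n\ge4$.

Suppose that $X$ is not empty. Let $m_2$ be the number of edges with both ends in $X$, and $m_1$ the number of edges with exactly one end in $X$. We have $m_2\le3|X|-3$: this is clear for $|X|\le2$, and follows from planarity for $|X|\ge3$. The edges counted by $m_1$ form a simple bipartite planar graph on $n$ vertices, so $m_1\le2n-4$. Therefore
$$
\sum_v(\deg v-6)^+=2m_2+m_1-6|X|\le2n-10 .
$$
This proves (2.1.2). ∎

### 2.2. A self-dual inequality for 5-dimensional polytopes

Let $P$ be a 5-polytope. For a polygon $T$ of $P$, we denote by $p(T)$ the number of its sides and by $q(T)$ the number of 3-faces containing it. The face figure $P/T$ is 2-dimensional and has $q(T)$ vertices. Thus
$$
p(T)\ge3,\qquad q(T)\ge3 .
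$$
An edge of a 3-face lies in exactly two polygons of that face. Hence
$$
\sum_Tp(T)=f_{12},\qquad \sum_Tq(T)=f_{23},\qquad \sum_Tp(T)q(T)=2f_{13}. \tag{2.2.1}
$$

We apply Lemma 2.1.1 to two families of graphs.

*Dual graphs of 3-faces.* For a 3-face $G$, the vertices of the dual graph are the polygons $T\subset G$. Its edges correspond to the edges of $G$, and the degree of $T$ is $p(T)$. Summing (2.1.1) and (2.1.2) over all $G$, we get
$$
f_{13}\le3f_{23}-6f_3, \tag{2.2.2}
$$
$$
\sum_Tq(T)\,(p(T)-6)^+\le2f_{23}-8f_3. \tag{2.2.3}
$$

*Graphs of edge figures.* For an edge $e$ of $P$, the face figure $P/e$ is a 3-polytope. Its vertices are the polygons $T\supset e$, its edges are the 3-faces containing $e$, and the degree of $T$ is $q(T)$. Summing over all $e$, we get
$$
f_{13}\le3f_{12}-6f_1, \tag{2.2.4}
$$
$$
\sum_Tp(T)\,(q(T)-6)^+\le2f_{12}-8f_1. \tag{2.2.5}
$$

The following observation connects the two families.

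**Lemma 2.2.1.** *For $p\ge3$ and $q\ge3$,*
$$
(p-6)(q-6)+p\,(q-6)^++q\,(p-6)^+\ge0. \tag{2.2.6}
$$

*Proof.* If $(p-6)(q-6)\ge0$, all three terms are non-negative. If $p<6<q$, the left side equals $(2p-6)(q-6)\ge0$. The case $q<6<p$ is symmetric. ∎

**Theorem 2.2.2 (about incidences).** *Every 5-polytope satisfies*
$$
2f_{12}+2f_{23}-f_{13}+4f_1+4f_3\le18f_2. \tag{2.2.7}
$$
*In particular,*
$$
f_{23}+8f_1+6f_3\le18f_2. \tag{2.2.8}
$$

*Proof.* By (2.2.1),
$$
\sum_T(p(T)-6)(q(T)-6)=2f_{13}-6f_{12}-6f_{23}+36f_2 .
$$
We sum (2.2.6) over all polygons and use (2.2.3) and (2.2.5). This gives
$$
0\le(2f_{13}-6f_{12}-6f_{23}+36f_2)+(2f_{12}-8f_1)+(2f_{23}-8f_3).
$$
Dividing by 2, we obtain (2.2.7).

Next we add (2.2.4) multiplied by $2/3$ and (2.2.2) multiplied by $1/3$:
$$
f_{13}\le2f_{12}+f_{23}-4f_1-2f_3 .
$$
Substitution of this bound in (2.2.7) gives (2.2.8). ∎

## 3. Small 3-dimensional faces: proofs and corollaries

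### 3.1. Proof of Theorem 0.1

Euler's relation for a 5-polytope is $f_0-f_1+f_2-f_3+f_4=2$. Since $f_0+f_4>2$, it gives
$$
f_1>f_2-f_3. \tag{3.1.1}
$$
From (2.2.8), (3.1.1) and (1.3.2), in this order, we get
$$
f_{23}\le18f_2-8f_1-6f_3<10f_2+2f_3\le42f_3 .
$$
This proves the theorem. ∎

### 3.2. Proof of Theorem 0.2

Take a 5-face of the given polytope. By Theorem 0.1, it has a 3-face $G$ with at most 41 facets. By (2.1.1) applied to the dual graph, $G$ has at most $3f_2(G)-6$ edges. Euler's formula then gives $f_0(G)\le2f_2(G)-4\le78$.

For the second statement, take the product of two $m$-gons. It is a 4-polytope. Each of its 3-faces is a prism over an $m$-gon and has $m+2$ facets, and $m$ can be taken arbitrarily large. ∎

### 3.3. Corollaries and remarks

A *complete flag* of a 5-polytope is a chain of faces $F_0\subset\dots\subset F_4$ with $\dim F_i=i$.

**Corollary 3.3.1.** *Every 5-polytope has an edge which lies in at most 41 polygons. The number of its complete flags is less than $960\min(f_1,f_3)$.*

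*Proof.* Theorem 0.1 for the dual polytope says that $f_{12}<42f_1$. This gives the first statement.

An edge $e$ of a 3-face $G$ has two vertices and lies in two polygons of $G$, and $G$ lies in two facets. So there are $8f_{13}$ complete flags. By (2.2.2) and (0.1),
$$
8f_{13}\le24f_{23}-48f_3<960f_3 .
$$
The bound with $f_1$ follows by duality. ∎

For comparison, Bondarenko and Poliakova [BP] bound the number of complete flags in dimension 5 by $O(N^{4/3})$, where $N$ is the total number of faces.

Following [PS], a 4-polytope $Q$ is called a *nonfacet* if there is no 5-polytope all of whose facets are combinatorially equivalent to $Q$.

**Corollary 3.3.2.** *A 4-polytope $Q$ with $f_2(Q)\ge21f_3(Q)$ is a nonfacet.*

*Proof.* Suppose that all facets of a 5-polytope $P$ are equivalent to $Q$. Each 3-face of $P$ lies in two facets of $P$, and each polygon of $Q$ lies in two facets of $Q$. Hence
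$$
2f_3(P)=f_4(P)\,f_3(Q),\qquad 2f_{23}(P)=2f_4(P)\,f_2(Q).
$$
It follows that $f_{23}(P)/f_3(P)=2f_2(Q)/f_3(Q)\ge42$. This contradicts Theorem 0.1. ∎

**Remark 3.3.3.** Let $P$ be dual to the cyclic 5-polytope with $n$ vertices. It is simple, and the Dehn–Sommerville equations [G] give
$$
f_3=\binom n2,\qquad f_2=4f_3-10n+20,\qquad f_{23}=3f_2 .
$$
As $n\to\infty$, we have $f_2/f_3\to4$ and $f_{23}/f_3\to12$. So the constant 4 in Theorem 1.3.2 is optimal, and the constant in Theorem 0.1 cannot be made smaller than 12. We do not know whether the inequality $f_{23}<12f_3$ holds for all 5-polytopes.
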